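\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\rS}{\mathrm{S}}
\newcommand{\rL}{\mathrm{L}}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{The weights of Siegel cusp forms of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
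For every $g\geq 45$, we determine the integers $k$ such that $\Sp_{2g}(\Z)$ has a nonzero scalar-valued Siegel cusp form of weight $k$. The answer depends on $k$ modulo $4$. Cusp forms begin at $g/2+6$ in even weight and, for $g$ even, at $g/2+1$ in weight $1 \bmod 4$ but only at $2g/3$ in weight $3 \bmod 4$.

We also give a formula for the dimension of the space of cusp forms whenever $2g>3k$, and solve the basis problem in odd weight in this range. The proofs compare Arthur's multiplicity formula with the poles of standard $\rL$-functions allowed by the doubling method.
\end{abstract}

\maketitle

\section{Introduction}

The group $\SL_2(\Z)$ has a nonzero cusp form of weight $k$ exactly when $k$ is even, at least $12$, and different from $14$. It is a classical problem to find the corresponding list for $\Gamma_g=\Sp_{2g}(\Z)$, that is, to decide when the space $\rS_k(\Gamma_g)$ of scalar-valued Siegel cusp forms of weight $k$ is nonzero. The cases $g=2$ and $g=3$ are due to Igusa \cite{igusa} and Tsuyumine \cite{tsuyumine}. Ta\"ibi \cite{taibidim} and Chenevier--Ta\"ibi \cite{CT} have computed the dimension of this space for $g\leq 8$ and $k>g$.

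In arbitrary genus, $\rS_k(\Gamma_g)$ vanishes if $kg$ is odd. It also vanishes if $k<g/2$, by the theory of singular forms of Freitag and Resnikoff \cite{freitag}. Further vanishing results in small weight were obtained by Duke--Imamo\u{g}lu \cite{DI}, Poor--Yuen \cite{PY} and Chenevier--Lannes \cite{CL}, and the spaces are now known for all $g$ when $k\leq 13$ \cite{CT}. This last result rests on a classification of cusp forms on general linear groups by Weil's explicit formula, which is available only in bounded weight.

In this paper we solve the problem in every genus $g\geq 45$.

\subsection{Statements}

\begin{thmintro}\label{thmA}
Let $g\geq 45$ and $k\in\Z$. We have $\rS_k(\Gamma_g)\neq 0$ if, and only if, one of the following holds:
\begin{itemize}
\item[(i)] $k$ is even and $k\geq g/2+6$;
\item[(ii)] $g$ is even, $k\equiv 1 \bmod 4$ and $k\geq g/2+1$;
\item[(iii)] $g$ is even, $k\equiv 3 \bmod 4$ and $k>2g/3$.
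\end{itemize}
\end{thmintro}

The least weight ${\rm k}(g)$ of a nonzero cusp form of genus $g\geq 45$ is therefore $4\lceil g/8\rceil+1$ for $g$ even, and $2\lceil g/4\rceil+6$ for $g$ odd. In particular it is odd in even genus. Table \ref{tab} compares it with the singular bound $g/2$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c||c|c|c|c|c|c|c|c}
$g \bmod 8$ & $0$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$\\ \hline
${\rm k}(g)-g/2$ & $1$ & $15/2$ & $4$ & $13/2$ & $3$ & $15/2$ & $2$ & $13/2$
\end{tabular}
\medskip
\caption{The least weight of a cusp form, for $g\geq 45$.}\label{tab}
\end{table}

The vanishing part of Theorem \ref{thmA} follows from a more precise result, valid in every genus. For $n\equiv 0 \bmod 8$, let ${\rm X}_n$ be a set of representatives for the isometry classes of positive definite even unimodular lattices of rank $n$. Let $\Alt^g(L)$ be the space of complex-valued alternating $g$-linear forms on $L$, and set
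$${\rm A}_n^g=\bigoplus_{L\in {\rm X}_n}\Alt^g(L)^{\Or(L)}.$$
Theta series with harmonic coefficients define a linear map
$$\vartheta:{\rm A}_n^g\longrightarrow \rS_{n/2+1}(\Gamma_g),\qquad
(\omega_L)\mapsto \sum_{L}\frac{1}{|\Or(L)|}\sum_{x\in L^g}\omega_L(x)\,e^{\pi i\,{\rm tr}((x\cdot x)Z)},$$
where $x\cdot x$ is the Gram matrix of $x$. We agree that $\rS_k(\Gamma_0)=\C$.

\begin{thmintro}\label{thmB}
Let $k,g\geq 1$ be integers with $2g>3k$.
\begin{itemize}
\item[(i)] If $k$ is even, then
$$\dim \rS_k(\Gamma_g)=\sum_{r\geq 0}\ \dim \rS_{2k-g-r}(\SL_2(\Z))\cdot\dim \rS_k(\Gamma_r).$$
\item[(ii)] If $k\equiv 1 \bmod 4$, then $\vartheta:{\rm A}_{2k-2}^g\rightarrow \rS_k(\Gamma_g)$ is an isomorphism.
\item[(iii)] If $k\equiv 3 \bmod 4$, then $\rS_k(\Gamma_g)=0$.
\end{itemize}
\end{thmintro}

Like the results of \cite{CL,CT}, both theorems rely on Arthur's endoscopic classification \cite{arthur}. For the ingredients of that classification left open in \cite{arthur}, see \cite{AGIKMS,HD}.

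\subsection{Ideas of the proofs and organization of the paper}

An eigenform has a standard parameter, which is a sum of blocks $\pi[d]$ with $\pi$ a cuspidal representation of some $\PGL_n$. For $k\leq g$, the Archimedean components that can occur were determined by M{\oe}glin and Renard \cite{MR}. They all contain a block whose length $d$ exceeds $2(g-k)$. When $2g>3k$, this block is so long that $\pi$ must have dimension $1$ or $2$, and all the other blocks are shorter. No classification of those other blocks is then needed.

If $\pi$ has dimension $2$, the multiplicity formula forces $k$ to be even, and it sets up a bijection with eigenforms of smaller genus. This is done in \S\ref{secpar}. If $\pi$ is trivial, the long block gives poles to the standard $\rL$-function, and the other blocks are too short to cancel them. We show in \S\ref{secdoub} that such a pole contradicts cuspidality in even weight, and that in odd weight it produces an even unimodular lattice of rank $2k-2$.

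Both theorems are proved in \S\ref{secproof}, where the forms of least weight are given by explicit parameters. In weight $3 \bmod 4$ they have a long block of dimension $3$, the symmetric square of an elliptic eigenform. This accounts for the constant $2/3$. Complements are gathered in \S\ref{seccomp}.

\subsection{Related results}

Our framework is that of \cite[\S 5]{CT}, where the results of \cite{MR} are applied to the weights $k\leq 13$. The use of poles of standard $\rL$-functions to recognize theta series goes back to B\"ocherer, Weissauer and Kudla--Rallis, and is carried out in \cite{CT} for those weights.

The closest result in unbounded weight is due to M\"uller \cite{muller}. Combining the multiplicity formula with a criterion of B\"ocherer, he shows that the ordinary theta series of the even unimodular lattices of rank $2k$ are linearly independent in genus $3k/2$. Our treatment of the trivial long block follows the same principle, and meets the same threshold.

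Some of the forms in Theorem \ref{thmA} were known. For $g$ even, those of case (i) are supplied by Ikeda's lifting \cite{ikeda1}, except when $2k-g=14$. The eigenforms counted in Theorem \ref{thmB} (i) have the parameters of Ikeda's Miyawaki lifts \cite{ikeda2}; Atobe \cite{atobe} obtained such forms from the multiplicity formula when the weight exceeds the genus. Theta series with alternating coefficients were studied by Freitag \cite{freitagharm}, and in weight $13$ by Chenevier and Ta\"ibi \cite{CTleech}.

\section{Standard parameters of Siegel eigenforms}\label{secpar}

Throughout the paper $k$ is a positive integer, and we set
$$a=g-k.$$
The inequality $2g>3k$ is equivalent to $k<2a$.

\subsection{Parameters}\label{params}

For $t\geq 1$, let $\delta_t$ be the representation of the Weil group of $\R$ induced from the character $z\mapsto (z/|z|)^t$ of $\C^\times$. Its determinant is $\sgn^{t+1}$. For $\eta\in\{1,\sgn\}$ and $w\geq t$, the local root numbers are
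\begin{equation}\label{roots}
\varepsilon(\delta_t\otimes\eta)=i^{t+1},\qquad \varepsilon(\delta_t\otimes\delta_w)=(-1)^{w+1}.
\end{equation}
The symbol $[d]$ denotes the tensor product with the irreducible representation of $\SL_2(\C)$ of dimension $d$. For $t+d$ odd, the \emph{segment} of $\delta_t[d]$ is the set of the $d$ consecutive integers from $(t-d+1)/2$ to $(t+d-1)/2$.

Let $\Psi(k,g)$ be the set of formal sums $\psi=\bigoplus_i\pi_i[d_i]$ of distinct \emph{blocks} $\pi_i[d_i]$ with the following properties.
\begin{itemize}
\item Each $\pi_i$ is a self-dual cuspidal automorphic representation of $\PGL_{n_i}$ over $\Q$, unramified at all primes. It is orthogonal if $d_i$ is odd, and symplectic if $d_i$ is even.
\item We have $\sum_i n_id_i=2g+1$, and the infinitesimal character of $\psi$ has the eigenvalues $0,\pm(k-1),\dots,\pm(k-g)$.
\end{itemize}
We write $[d]$ for $1[d]$, and we identify $\pi_{i,\infty}$ with its Langlands parameter. By Clozel's purity lemma, this parameter is a sum of copies of $1$, $\sgn$ and some $\delta_t$. Thus $\psi_\infty$ is the sum of a \emph{unipotent part} $\psi_u$, made of terms $\eta[d]$ with $d$ odd, and of terms $\delta_t[d]$ with $t+d$ odd. The segments of the latter are called the segments of $\psi$. The global root numbers $\varepsilon(\pi_i\times\pi_j)$ are equal to their Archimedean factors.

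The square-integrable holomorphic modular forms of weight $k$ for $\Gamma_g$ have a basis of Hecke eigenforms. By \cite{arthur}, each eigenform $F$ has a parameter $\psi\in\Psi(k,g)$ which gives its Satake parameters. Its standard $\rL$-function, without Archimedean factor, is
\begin{equation}\label{Lfun}
\rL(s,F)=\prod_i\ \prod_{j=1}^{d_i}\rL\Big(s+\frac{d_i+1}{2}-j,\,\pi_i\Big).
\end{equation}
We denote by ${\rm m}(\psi)$ the dimension of the eigenspace attached to $\psi$. For $k>g$, all these forms are cuspidal. For $g=0$ the only parameter is $[1]$, and we set ${\rm m}([1])=1$.

We shall use three sources of blocks (see \cite[Chap.~9]{CL}).
\begin{itemize}
\item For $w=11$ or $w\geq 15$ odd, $\Delta_w$ denotes a representation of $\PGL_2$ generated by an eigenform in $\rS_{w+1}(\SL_2(\Z))$. It is symplectic, with Archimedean parameter $\delta_w$.
\item The Gelbart--Jacquet lift $\Sym^2\Delta_w$ is orthogonal, with Archimedean parameter $\delta_{2w}\oplus\sgn$.
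\item Consider a cuspidal eigenform for $\Gamma_2$ of weight $\Sym^j\otimes\det^\kappa$, with $\kappa\geq 3$, and with $j>0$ or $\kappa$ odd. It transfers to a symplectic cuspidal representation of $\PGL_4$, with Archimedean parameter $\delta_{j+2\kappa-3}\oplus\delta_{j+1}$.
\end{itemize}

\subsection{The multiplicity formula}

We say that $\psi\in\Psi(k,g)$ is of \emph{type} (I) if $2k>g+1$, if $\dim\psi_u=1$, and if its segments are pairwise disjoint.

For $k\leq g$, let $D$ be the largest $d$ such that some $\eta[d]$ occurs in $\psi_u$. We say that $\psi$ is of \emph{type} (H) if
$$\psi_\infty=\sgn^\ell[D]\oplus\psi',\qquad \dim\psi'=2\ell,$$
and if we are in one of the two cases
\begin{itemize}
\item[(H1)] $\ell=k$ and $D=2a+1$;
\item[(H2)] $\ell=k-1$, $D=2a+3$ and $g\leq 2k-2$.
\end{itemize}

When $\psi_u$ is irreducible, there is a unique index $i_0$ such that $n_{i_0}$ is odd. For $i\neq i_0$ we then set
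$$\epsilon_i=\prod_{j\neq i}\varepsilon(\pi_i\times\pi_j)^{\min(d_i,d_j)},\qquad
\chi_i=\begin{cases}(-1)^{n_id_i/4}&\text{if $d_i$ is even,}\\ (-1)^{e_i}&\text{if $d_i$ is odd.}\end{cases}$$
Here $e_i$ is the number of even integers $j$, with $1\leq j<k$, such that $\delta_{2(k-j)}$ occurs in $\pi_{i,\infty}$.

\begin{thm}[Arthur, Arancibia--M{\oe}glin--Renard, M{\oe}glin--Renard]\label{amf}
Let $\psi\in\Psi(k,g)$.
\begin{itemize}
\item[(a)] We have ${\rm m}(\psi)\leq 1$, and ${\rm m}(\psi)=0$ unless $\psi$ is of type {\rm (I)} or {\rm (H)}.
\item[(b)] If $\psi$ is of type {\rm (I)}, then ${\rm m}(\psi)=1$ if, and only if, $\chi_i=\epsilon_i$ for all $i\neq i_0$.
\item[(c)] The same criterion holds if $\psi$ is of type {\rm (H)}, provided that $\psi_u$ is irreducible, that $d_i$ is even for all $i\neq i_0$, and that the segments of $\psi$ form a partition of $\{0,\dots,k-1\}$ in case {\rm (H1)}, or of $\{0,\dots,k-1\}\smallsetminus\{a+1\}$ in case {\rm (H2)}.
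\end{itemize}
\end{thm}

This is Arthur's multiplicity formula \cite[Thm.~1.5.2]{arthur}, made explicit for the lowest weight module of scalar weight $k$. For $k>g$ it is \cite[Thm.~8.5.2]{CL}, which applies by \cite{AMR}. For $k\leq g$, the packets containing this module are listed in \cite[\S 7]{MR}, and its character is computed in \cite[\S 18]{MR}; see also \cite[\S 5]{CT}.

In assertion (c), the hypothesis on the segments makes $\psi'$ an Adams--Johnson parameter of the compact group $\Or(2\ell)$. Its packet contains the trivial representation in case (H1), and the $g$-th exterior power of the standard representation in case (H2). The theta lift of this representation is our lowest weight module, which is the condition required in \cite{MR}. The character takes the value $(-1)^{d/2}$ on a summand $\delta_t[d]$ with $d$ even, whence the formula for $\chi_i$.

\subsection{Lifts with a long block}

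\begin{prop}\label{lift}
Assume $k<g$. Let $0\leq r\leq 2a$, let $t=2k-g-r-1$, and assume given a representation $\Delta_t$. Let $\psi_1\in\Psi(k,r)$ be of type {\rm (I)}, or $\psi_1=[1]$ if $r=0$. Then
$$\psi=\Delta_t[g-r]\oplus\psi_1$$
is an element of $\Psi(k,g)$ of type {\rm (I)}. We have ${\rm m}(\psi)={\rm m}(\psi_1)$ for $k$ even, and ${\rm m}(\psi)=0$ for $k$ odd. Any eigenform with parameter $\psi$ is cuspidal.
\end{prop}

\begin{proof}
Set $d=g-r=t+1+2a$, an even integer. The segment of $\delta_t[d]$ is $\{-a,\dots,k-r-1\}$. We have $r<k$, so the segments of $\psi_1$ form a partition of $\{k-r,\dots,k-1\}$. This gives the first assertion. It also shows that each block $\pi_j[d_j]$ of $\psi_1$ satisfies
\begin{equation}\label{short}
d_j\leq\max(r,1)\leq 2a<d,
\end{equation}
and that each summand $\delta_w$ of $\pi_{j,\infty}$ has $w>t$. For such a summand, \eqref{roots} gives $\varepsilon(\delta_t\otimes\delta_w)=(-1)^{w+1}=(-1)^{d_j}$.

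Consider first the condition of Theorem \ref{amf} (b) for the block $\Delta_t[d]$. Its sign $\chi$ is $(-1)^{d/2}$. In its sign $\epsilon$, the unipotent part of $\psi$ contributes $(-1)^{(t+1)/2}$, and a segment of $\psi_1$ of length $d_j$ contributes $(-1)^{d_j^2}=(-1)^{d_j}$. These lengths add up to $r$. The condition thus says that the integer
$$\frac d2+\frac{t+1}{2}+r=k$$
is even.

Consider next a block $\pi_j[d_j]$ of $\psi_1$ with $j\neq i_0$. The sign $\chi_j$ is the same for $\psi$ and for $\psi_1$. The two signs $\epsilon_j$ differ by
$$\varepsilon(\pi_j\times\Delta_t)^{d_j}=(-1)^{d_jn_j/2}.$$
This is $1$ if $d_j$ is even. If $d_j$ is odd, then $\pi_{j,\infty}$ is a sum of $n_j/2$ representations of determinant $\sgn$. Its determinant is trivial, so $n_j/2$ is even and the sign is $1$ again. This proves the formula for ${\rm m}(\psi)$.

Finally, let $F$ be an eigenform with parameter $\psi$, and assume that its image under the Siegel operator is nonzero. By Zharkovskaya's relation \cite[Chap.~IV]{freitag}, $p^a$ is an eigenvalue of the Satake parameter of $F$ at each prime $p$. Now the Satake eigenvalues $\alpha$ of a unitary cuspidal representation of ${\rm GL}_n$ satisfy $p^{-1/2}<|\alpha|<p^{1/2}$ \cite{JS2}. As $d$ is even, no eigenvalue of $\Delta_t[d]$ has an integral power of $p$ as its absolute value. The eigenvalues of $\pi_j[d_j]$ have absolute value $<p^{d_j/2}\leq p^a$ by \eqref{short}. This is a contradiction.
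\end{proof}

As $r<k$ in this proposition, the parameters $\psi_1$ with ${\rm m}(\psi_1)=1$ index a basis of $\rS_k(\Gamma_r)$. We obtain:

\begin{cor}\label{lower}
For $k<g$ and $k$ even, the eigenforms of Proposition \ref{lift} span a subspace of $\rS_k(\Gamma_g)$ of dimension
$$\sum_{0\leq r\leq 2a}\dim\rS_{2k-g-r}(\SL_2(\Z))\cdot\dim\rS_k(\Gamma_r).$$
\end{cor}

\subsection{The parameters in the range $2g>3k$}

\begin{prop}\label{shape}
Assume $2g>3k$, and let $\psi\in\Psi(k,g)$ satisfy ${\rm m}(\psi)=1$. One of the following holds:
\begin{itemize}
\item[(1)] $k$ is even and $\psi$ is one of the parameters of Proposition \ref{lift};
\item[(2)] $k$ is even, $[2a+1]$ is a block of $\psi$, and the other blocks have $d_i\leq 2a-1$;
\item[(3)] $k$ is odd, $g\leq 2k-2$, $[2a+3]$ is a block of $\psi$, and the other blocks have $d_i\leq 2a+1$.
\end{itemize}
\end{prop}

\begin{proof}
Recall that $k<2a$. Assume first that $\psi$ is of type (I), so that $a<k-1$, and let $U$ be the union of its segments. By the condition on the infinitesimal character, the multiset $U\sqcup(-U)$ consists of the integers $x$ with $|x|\leq a$, taken twice, and of those with $a<|x|\leq k-1$, taken once. Hence $U$ contains $\{-a,\dots,a\}$. A segment has a positive midpoint, so if it contains some $x<0$ it contains $-x$ as well. Hence $U$ contains no $x<-a$, and $U=\{-a,\dots,k-1\}$.

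Let $\delta_t[d]$ be the summand whose segment begins at $-a$, and let $\pi[d]$ be the block which contains it. We have $d=t+1+2a\geq 2a+2$. As $\dim\psi_u=1$, no character occurs in $\pi_\infty$. If $\pi$ had dimension $>2$, the set $U$ would contain two disjoint segments of length $d$. This would give $4a+4\leq g=k+a$, which is absurd. So $\pi$ has dimension $2$, and is some $\Delta_t$. The integer $r=g-d$ satisfies $r\leq k-a-2<2a$, and the remaining segments form a partition of $\{k-r,\dots,k-1\}$. Thus $\psi$ is as in Proposition \ref{lift}, which also shows that $k$ is even.

Assume now that $\psi$ is of type (H). Let $\pi[D]$ be a block containing $\sgn^\ell[D]$, and let $n$ be the dimension of $\pi$. A self-dual cuspidal representation of $\PGL_2$ is symplectic, and $D$ is odd, so $n\neq 2$. If $n\geq 3$, we get
$$2D\leq(n-1)D\leq\dim\psi'\leq 2k,$$
which contradicts $D>2a>k$. So $\pi=1$, and $\ell$ is even. This means that $k$ is even in case (H1), and odd in case (H2).

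Let $\pi_i[d_i]$ be another block. If $n_i=1$, then $d_i$ is odd, at most $D$, and different from $D$, so $d_i\leq D-2$. If $n_i\geq 2$, then $2d_i\leq\dim\psi'\leq 2k$, so $d_i\leq 2a-1$.
\end{proof}

\section{The doubling formula for standard $\rL$-functions}\label{secdoub}

\subsection{The basic identity}

Let $F\in\rS_k(\Gamma_g)$ be an eigenform, and let $\varpi$ be the cuspidal representation of $\Sp_{2g}$ that it generates. Let $E(h,s,\Phi)$ be the Siegel Eisenstein series on $\Sp_{4g}$ attached to the trivial character and to a standard section $\Phi$, spherical at all primes. The variable is normalized so that the functional equation relates $s$ and $-s$. For $f_1,f_2\in\varpi$ spherical at all primes, and factorizable data, the doubling identity reads
\begin{equation}\label{doubling}
\iint E(\iota(h_1,h_2),s,\Phi)\,\overline{f_1(h_1)}\,f_2(h_2)\,{\rm d}h_1{\rm d}h_2
={\rm Z}_\infty(s)\,\frac{\rL(s+\frac12,F)}{b(s)}.
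\end{equation}
Here $\iota$ is the doubling embedding, ${\rm Z}_\infty$ is the Archimedean zeta integral, and
$$b(s)=\zeta\big(s+g+\tfrac12\big)\prod_{j=1}^g\zeta(2s+2j-1).$$
The function $b$ is holomorphic and nonzero for ${\rm Re}\,s>0$. We shall use the following results.

\begin{itemize}
\item[(D1)] The poles of $E(h,s,\Phi)$ with ${\rm Re}\,s>0$ are at most simple \cite[Thm.~1.1]{KR}.

\item[(D2)] Given $s_0\in\C$, the Archimedean data may be chosen so that ${\rm Z}_\infty$ does not vanish at $s_0$ \cite[\S 7.2]{KR}.

\item[(D3)] For $k$ even, take $\Phi_\infty$ of scalar weight $k$, and take for $f_1,f_2$ the vectors defined by $F$. Then
$${\rm Z}_\infty\big(s-\tfrac12\big)=c(s)\prod_{j=1}^g\frac{\Gamma(\frac{s+k-j}{2})}{\Gamma(\frac{s+k+j}{2})},$$
with $c$ entire and nowhere zero \cite{bocherer}.

\item[(D4)] Let $m$ be even with $4\leq m\leq 2g$. The residues of the Siegel Eisenstein series at $s=(2g+1-m)/2$ lie in a direct sum $\bigoplus_V{\rm R}(V)$, indexed by the rational quadratic spaces $V$ of dimension $m$ and trivial discriminant. Here ${\rm R}(V)\simeq\bigotimes_v{\rm R}(V_v)$, where ${\rm R}(V_v)$ is the space of $\Or(V_v)$-coinvariants of the Weil representation of $\Sp_{4g}(\Q_v)$. For $V$ anisotropic, ${\rm R}(V)$ is the space of integrals of theta functions over the adelic quotient of $\Or(V)$ \cite[\S\S 3, 4 and 6]{KR}.

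\item[(D5)] For such an $m$ and a prime $p$, the representations ${\rm R}(V_p)$ attached to the split and to the nonsplit space are two non-isomorphic irreducible subrepresentations of one degenerate principal series \cite{KR2}.
\end{itemize}

The degenerate principal series in (D5) has a unique spherical line. It lies in the representation attached to the split space, since it is spanned by the image of the characteristic function of $L_p^{2g}$, with $L_p$ an even unimodular lattice. So ${\rm R}(V_p)$ has no nonzero spherical vector when $V_p$ is not split.

\subsection{Even weight}

\begin{prop}\label{nopole}
Assume that $k$ is even and $k<g$. For any eigenform $F\in\rS_k(\Gamma_g)$, the function $\rL(s,F)$ is holomorphic at $s=a$.
\end{prop}

\begin{proof}
Take the data of (D3), and consider \eqref{doubling} at the point $a-\frac12>0$. The left-hand side has at most a simple pole there, by (D1). On the right-hand side, $b$ is holomorphic and nonzero, and ${\rm Z}_\infty$ has a simple pole, which comes from the factor with $j=g$. So $\rL(s,F)$ has no pole at $a$.
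\end{proof}

\subsection{Odd weight}

We recall two facts about the local theta correspondence over $\R$.

\begin{itemize}
\item[(T1)] Let $n$ be even and $1\leq g\leq n$. The representation $\Lambda^g\C^n$ of the compact group $\Or(n)$ occurs in the Weil representation of $\Or(n)\times\Sp_{2j}(\R)$ if, and only if, $j\geq g$. For $j=g$ it corresponds to the lowest weight module of scalar weight $n/2+1$. The lowest weight vectors are the products of the Gaussian with the alternating $g$-linear forms \cite{KV}.

\item[(T2)] Suppose that an irreducible representation of $\Sp_{2g}(\R)$ is a quotient of the Weil representations attached to two quadratic spaces of even dimension, of signatures $(p,q)$ and $(p',q')$. If $p-q$ and $p'-q'$ are distinct and congruent modulo $4$, then $p+q+p'+q'\geq 4g+4$ \cite[\S 7]{SZ}.
\end{itemize}

\begin{prop}\label{pole}
Assume that $k$ is odd and $k<g\leq 2k-2$. Let $F\in\rS_k(\Gamma_g)$ be an eigenform such that $\rL(s,F)$ has a pole at $s=a+2$. Then $k\equiv 1 \bmod 4$, and $F$ is not orthogonal to $\vartheta({\rm A}_{2k-2}^g)$.
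\end{prop}

\begin{proof}
Set $m=2k-2$, a multiple of $4$ with $4\leq m\leq 2g$. Set also $s_0=a+\frac32=(2g+1-m)/2$. By (D2), we may choose the data so that the right-hand side of \eqref{doubling} has a pole at $s_0$. The residue of $E$ at $s_0$ then has a nonzero pairing with $\overline{f_1}\otimes f_2$. By (D4), the same holds for its component $E_V\in{\rm R}(V)$, for some $V$ of dimension $m$.

This component is spherical at all primes. By (D5), $V_p$ is split for every $p$. The product formula for Hasse invariants shows that the signature $(p_\infty,q_\infty)$ of $V$ satisfies $p_\infty\equiv q_\infty \bmod 8$.

The nonvanishing of the pairing also shows that $\varpi_\infty$ is a quotient of the Weil representation of $\Sp_{2g}(\R)$ attached to $V_\infty$. By (T1) and $g\leq m$, it is a quotient of the one attached to the signature $(m,0)$ as well. As $2m<4g+4$, (T2) shows that $V$ is positive definite. So $8$ divides $m$, that is $k\equiv 1 \bmod 4$.

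Fix an even unimodular lattice $L\subset V$, and let $\varphi_0$ be the characteristic function of $(L\otimes\widehat{\Z})^g$. By (D4) and (D5), $E_V$ is the integral over the adelic quotient of $\Or(V)$ of a theta function whose finite component is $\varphi_0\otimes\varphi_0$. Its pairing with $\overline{f_1}\otimes f_2$ is therefore a finite sum of inner products of theta lifts of $f_1$ and $f_2$ to $\Or(V)$. It follows that the lift of $f_1$ by $\varphi_\infty\otimes\varphi_0$ is nonzero for some $\varphi_\infty$.

As a function of $\varphi_\infty$ and of the Archimedean component of $f_1$, this lift factors through the $\Or(m)$-representation paired with $\varpi_\infty$, which is $\Lambda^g\C^m$. By (T1), it remains nonzero when $f_1$ is the vector defined by $F$, and $\varphi_\infty$ is the product of the Gaussian with a suitable alternating form. The values of this last lift are, up to nonzero constants, Petersson products of $F$ with elements of $\vartheta({\rm A}_m^g)$.
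\end{proof}

For $n\equiv 0 \bmod 8$, let $V$ be the rational quadratic space spanned by the lattices of ${\rm X}_n$. The space ${\rm A}_n^g$ is the space of automorphic forms of level one for $\Or(V)$ with coefficients in the $g$-th exterior power. By the Eichler commutation relations (\cite{rallis}, \cite[\S 7.1]{CL}), the image of $\vartheta$ is stable under the Hecke operators of $\Gamma_g$. For $g\geq n/2$, every Hecke operator of $\Or(V)$ is matched by one of $\Gamma_g$, so the kernel of $\vartheta$ is stable under the Hecke operators of $\Or(V)$.

\begin{prop}\label{inj}
If $k\equiv 1 \bmod 4$ and $2g>3k$, then $\vartheta$ is injective on ${\rm A}_{2k-2}^g$.
\end{prop}

\begin{proof}
Set $n=2k-2$. For $g>n$ we have ${\rm A}_n^g=0$. For $g=n$, let $x$ be a basis of some $L\in{\rm X}_n$. The Fourier coefficient of $\vartheta(\omega)$ at the Gram matrix of $x$ is $\omega_L(x)$, which proves the result in this case.

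Assume $g<n$. It is enough to show $\vartheta(\omega)\neq 0$ for an eigenform $\omega$. Let $\sigma$ be the automorphic representation of $\Or(V)$ generated by $\omega$. Its theta lifts to $\Sp_{2j}$ vanish for $j<g$, by (T1). Since $n-1<2g\leq 2(n-1)$, the Rallis inner product formula of Gan, Qiu and Takeda \cite{GQT} applies. It expresses the square of the Petersson norm of $\vartheta(\omega)$, up to a nonzero constant, as the value at $s_0=g-\frac{n-1}{2}$ of the doubling zeta integral of $\sigma$.

The Archimedean factor of this value is the integral over $\Or(n)$ of a matrix coefficient of $\Lambda^g\C^n$ against its conjugate, so it is positive. The product of the other factors is
$$\rL\big(s_0+\tfrac12,\sigma\big)=\rL(a+2,\sigma),$$
divided by a product of values of $\zeta$ at real points $>1$. It remains to see that the Euler product of $\rL(s,\sigma)$ converges absolutely at $a+2$.

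By \cite{taibimult}, the Satake parameters of $\sigma$ are given by a sum $\bigoplus_i\pi_i[d_i]$ of dimension $n$, which has the infinitesimal character of $\Lambda^g\C^n$. The eigenvalues of this character are the $\pm x$ with $0\leq x\leq k-1$ and $x\neq a+1$. If $n_i=1$, then $d_i\leq 2a+1$, since $a+1$ is not an eigenvalue. If $n_i\geq 2$, then $d_i\leq n/2<2a$. So $\rL(a+2,\sigma)$ is a product of values $\rL(x,\pi_i)$ with $x\geq 2$. These are absolutely convergent Euler products \cite{JS2}.
\end{proof}

\section{Proof of the main theorems}\label{secproof}

\subsection{Proof of Theorem \ref{thmB}}

Assume $2g>3k$. Let $F\in\rS_k(\Gamma_g)$ be an eigenform. Its parameter falls in one of the three cases of Proposition \ref{shape}.

Suppose that we are in case (2), and consider \eqref{Lfun} at $s=a$. The block $[2a+1]$ contributes the factors $\zeta(s+j)$ with $|j|\leq a$. As $\zeta(0)\neq 0$, their product has a pole at $a$. The other blocks contribute factors $\rL(s+j,\pi_i)$ with $|j|\leq a-1$. None of them vanishes at $a$, because the $\rL$-function of a unitary cuspidal representation has no zero with real part $\geq 1$ \cite{JS1,JS2}. So $\rL(s,F)$ has a pole at $a$, which contradicts Proposition \ref{nopole}.

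For $k$ even, we are therefore in case (1), and $\dim\rS_k(\Gamma_g)$ is given by Corollary \ref{lower}. The restriction $r\leq 2a$ may be dropped there, since a nonzero term has $r\leq k-a-12$. This proves (i).

For $k$ odd, we are in case (3). The block $[2a+3]$ contributes the factors $\zeta(s+j)$ with $|j|\leq a+1$, whose product has a pole at $a+2$. The other factors $\rL(s+j,\pi_i)$ have $|j|\leq a$, so they do not vanish at $a+2$. Thus Proposition \ref{pole} applies to $F$, and $k\equiv 1\bmod 4$. This proves (iii).

For $k\equiv 1 \bmod 4$, the same proposition shows that the orthogonal complement of the image of $\vartheta$ contains no eigenform. This complement is Hecke stable, so it is zero. Together with Proposition \ref{inj}, this proves (ii). \hfill$\square$

\subsection{Proof of Theorem \ref{thmA}: vanishing}

There is no cusp form with $k\leq 0$, or with $kg$ odd. If $k$ is even and $k<g/2+6$, then $3k\leq\frac32(g+11)<2g$, and every term in Theorem \ref{thmB} (i) vanishes. If $g$ is even, $k\equiv 1\bmod 4$ and $k\leq g/2$, then $2g>3k$ and ${\rm A}_{2k-2}^g=0$, so Theorem \ref{thmB} (ii) applies. If $k\equiv 3 \bmod 4$ and $k\leq 2g/3$, then $3k<2g$ by parity, and Theorem \ref{thmB} (iii) applies.

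\subsection{Proof of Theorem \ref{thmA}: existence}\label{exist}

Multiplication by the theta series of the lattice ${\rm E}_8$ embeds $\rS_k(\Gamma_g)$ in $\rS_{k+4}(\Gamma_g)$. It is thus enough to treat the least weight allowed in each class modulo $4$.

\medskip\noindent\emph{Even weight.} We may assume $12\leq 2k-g\leq 19$. Then $a\geq 13$ and $k\geq 30$. Choose $r\in\{0,1,2,3\}$ such that $2k-g-r$ is $12$, $16$ or $18$. We have $\rS_k(\Gamma_r)\neq 0$. This is clear for $r\leq 1$. For $r=2,3$, it follows from the existence of cusp forms of weights $12$ and $14$ \cite{igusa,tsuyumine}. Corollary \ref{lower} gives $\rS_k(\Gamma_g)\neq 0$.

\medskip
From now on $k$ is odd and $g\geq 46$ is even, so $a$ is odd. Every modular form of weight $k$ for $\Gamma_g$ is cuspidal, as $k(g-1)$ is odd. It is enough to find $\psi$ with ${\rm m}(\psi)=1$. We shall exhibit a parameter as in Theorem \ref{amf} (c) such that
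\begin{equation}\label{good}
d_i<D\quad\text{and}\quad n_id_i\equiv 0 \bmod 8,\qquad\text{for all } i\neq i_0.
\end{equation}
This gives $\chi_i=1$. It also gives $\epsilon_i=1$, since all the exponents $\min(d_i,d_j)$ are even. Hence ${\rm m}(\psi)=1$. In the formulas below, a block $\pi[0]$ is to be omitted.

\medskip\noindent\emph{Weight $1$ modulo $4$.} We may assume that $j=2k-2-g$ lies in $\{0,2,4,6\}$. We have $a=k-2-j$ and $a\geq 19$. The parameters will be of type (H2), with $D=2a+3$.

If $j\in\{0,4\}$, then $a\equiv 3 \bmod 4$. We take
$$\psi=[2a+3]\oplus\Delta_a[a+1]\oplus\Delta_{k+a+1}[j].$$
Its segments are $\{0,\dots,a\}$ and $\{a+2,\dots,k-1\}$, and \eqref{good} holds.

If $j\in\{2,6\}$, then $a\equiv 1\bmod 4$ and $a\geq 21$. By Tsushima's formula \cite{tsushima}, $\Gamma_2$ has nonzero cusp forms of weights $\Sym^{12}\otimes\det^6$ and $\Sym^{12}\otimes\det^7$. Viewed as homogeneous polynomials in two variables, they have a nonzero product, of weight $\Sym^{24}\otimes\det^{13}$. Multiplying by a power of the theta series of ${\rm E}_8$, we get a nonzero cusp form of weight $\Sym^{24}\otimes\det^{a-8}$. Let $\Pi$ be the transfer to $\PGL_4$ of an eigenform of this weight. We have $\Pi_\infty=\delta_{2a+5}\oplus\delta_{25}$, and we take
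$$\psi=[2a+3]\oplus\Delta_{11}[12]\oplus\Pi[2]\oplus\Delta_{a+14}[a-13]\oplus\Delta_{k+a+3}[j-2].$$
Its segments are
$$\{0,\dots,11\},\ \ \{12,13\},\ \ \{14,\dots,a\},\ \ \{a+2,a+3\},\ \ \{a+4,\dots,k-1\},$$
and \eqref{good} holds.

\medskip\noindent\emph{Weight $3$ modulo $4$.} We may assume that $r=3k-2g-1$ lies in $\{0,4,8\}$. We have $k=2a+1+r$ and $g=3a+1+r$. So either $a\geq 15$, or $(k,g)=(35,48)$. The parameters will be of type (H1), with $D=2a+1$.

If $a\geq 15$, we take
\begin{equation}\label{sym}
\psi=\Sym^2\Delta_a[2a+1]\oplus\Delta_{k+2a}[r].
\end{equation}
Its unipotent part is $\sgn[2a+1]$, as required for $k$ odd. Its segments are $\{0,\dots,2a\}$ and $\{2a+1,\dots,k-1\}$, and \eqref{good} holds.

For $(k,g)=(35,48)$, let $\Pi'$ be the transfer to $\PGL_4$ of Igusa's cusp form of weight $35$ and genus $2$. We have $\Pi'_\infty=\delta_{67}\oplus\delta_1$, and we take
$$\psi=\Sym^2\Delta_{15}[27]\oplus\Pi'[2]\oplus\Delta_{61}[4].$$
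Its unipotent part is $\sgn[27]$. Its segments are $\{0,1\}$, $\{2,\dots,28\}$, $\{29,\dots,32\}$ and $\{33,34\}$, and \eqref{good} holds. This completes the proof. \hfill$\square$

\section{Complements: explicit dimensions and optimality}\label{seccomp}

\subsection{Explicit dimensions}

Only the genera $r\leq 2k-g-12$ occur in Theorem \ref{thmB} (i). The formulas of \cite{taibidim,CT} therefore give $\dim\rS_k(\Gamma_g)$ explicitly for $k$ even, $2g>3k$ and $2k-g\leq 20$. For instance, for all even $k\geq 28$ we have
$$\dim\rS_k(\Gamma_{2k-12})=1,\qquad \dim\rS_k(\Gamma_{2k-13})=\dim\rS_k(\SL_2(\Z)).$$
The first space is spanned by the Ikeda lift of the discriminant function.

\subsection{On the assumption $2g>3k$}

This assumption cannot be weakened in Theorem \ref{thmB} (iii). Indeed, the parameter \eqref{sym} with $r=0$ makes sense whenever $\Delta_a$ exists. Each eigenform $f\in\rS_{a+1}(\SL_2(\Z))$ thus gives a cuspidal eigenform $F$ of weight $k=2a+1$ and genus $g=3a+1$, with
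$$\rL(s,F)=\prod_{j=-a}^{a}\rL(s+j,\Sym^2 f),$$
and here $2g=3k-1$. The first example has weight $23$ and genus $34$. Our proof gives no formula for the Fourier coefficients of these forms, and it would be interesting to have one.

\subsection{On the assumption $g\geq 45$}

Some lower bound on $g$ is necessary in Theorem \ref{thmA}: the pair $(k,g)=(13,22)$ satisfies condition (ii), yet $\rS_{13}(\Gamma_{22})=0$ by \cite{CT}. We do not claim that $45$ is optimal, and we leave open the determination of the exceptions in smaller genus. The vanishing part of Theorem \ref{thmA} holds for all $g\geq 34$, with the same proof. The stronger assumption serves only to ensure that the forms of genus $1$ and $2$ used in \S\ref{exist} exist.

\end{document}
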